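\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{claimproof}{\par\noindent\emph{Proof:}\space}{\hfill$\blacksquare_{Claim}$\medskip}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Age}{Age}
\newcommand{\C}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathbb Q}

\title{Dependent homogeneous structures\\ in a fixed finite language}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We extend finiteness theorems from Lachlan's theory of stable homogeneous structures to dependent (NIP) structures, without assuming rosiness. For each finite relational language $L$, one polynomial bounds the number of types over finite sets in all dependent homogeneous $L$-structures. This is the analogue of the Cherlin--Lachlan bound on rank.

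We deduce that these structures are well-quasi-ordered by embeddability, that finitely many of them contain all the others, and that each is determined up to finitely many possibilities by a finite list of dimensions. Only finitely many of them have the Ramsey property.
\end{abstract}

\section{Introduction}

Lachlan's theory fixes a finite relational language $L$ and describes all the stable homogeneous $L$-structures at once, the finite ones included. They fall into finitely many families, and the members of a family differ by finitely many dimensions \cite{Lac,KL}. The list is finite because a suitable rank has a bound depending only on $L$. That bound was proved by Lachlan and Shelah \cite{LS} for binary languages, and in general by Cherlin and Lachlan \cite{CL}, using the classification of the finite simple groups. Some hypothesis such as stability is needed: Henson \cite{Hen} constructed continuum many homogeneous directed graphs, among them infinite antichains for embeddability.

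Simon \cite{Si} proposed extending the classification to dependent structures. He classified the primitive $\omega$-categorical ones of rank 1, and showed that only finitely many of those have a given number of 4-types. Onshuus and Simon \cite{OS} then treated the finitely homogeneous dependent structures that are rosy. They coordinatized them, constructed distal expansions, and concluded that there are countably many. Rosiness excludes trees, and their results do not give a finite description of the structures in a given language.

In this paper we prove finiteness theorems for the class of all dependent homogeneous $L$-structures. A dependent homogeneous structure has polynomially many types over finite sets. Our first result, Theorem \ref{th:uniform}, says that the polynomial depends only on the language.

\begin{thm*}[Uniform dependence]
For every finite relational language $L$ there is an integer $d$ such that, in every dependent homogeneous $L$-structure, there are at most $n^d$ 1-types over any set of size $n\geq 2$.
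\end{thm*}

In particular, among homogeneous $L$-structures, dependence is expressed by a single universal sentence, and it is preserved under ultraproducts.

The class itself is infinite in general. For example, the leaves of the generic tree with $k$-fold branching form a dependent structure which is homogeneous in one ternary relation, for every $k$. Parameters such as $k$ are recorded by the \emph{dimensions} of a structure $M$ (Definition \ref{def:dim}). These are the maximal lengths, possibly infinite, of the indiscernible sequences in $M$ of each of finitely many kinds. The second main result is Theorem \ref{th:finite}.

\begin{thm*}[Finiteness]
Let $L$ be a finite relational language, and let $\C$ be the class of dependent homogeneous $L$-structures, up to isomorphism.
\begin{enumerate}
\item $\C$ is well-quasi-ordered by embeddability.
\item For every $k$ there are finitely many $M_1,\dots,M_t\in\C$ such that each $M\in\C$ embeds in some $M_i$ with the same substructures of size at most $k$ as $M$.
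\item For every $n$, only finitely many members of $\C$ have all their finite dimensions at most $n$. In particular, the dimensions determine a member of $\C$ up to finitely many possibilities.
\end{enumerate}
\end{thm*}

We also show that only finitely many members of $\C$ have the Ramsey property (Corollary \ref{cor:ramsey}). In one respect these statements are weaker than Lachlan's. He obtains an exact parametrization of each family by its dimensions, whereas our invariants are only shown to be finite-to-one.

The proof of uniform dependence treats infinite and finite configurations separately. Section \ref{sec:dp} bounds the dp-rank in terms of $L$, by a pigeonhole argument modelled on the bound for thorn-rank in \cite[Proposition 3.2]{OS}. This says nothing about finite structures, which have dp-rank 0. In Section \ref{sec:finite} we attach a finite permutation group to each structure and tuple of parameters, and control it using the work of Cherlin and Hrushovski \cite{CH}. Through that work, our results depend on the classification of the finite simple groups. Section \ref{sec:uniform} shows that large shattered sets would violate one of the two bounds. In Section \ref{sec:bounds} we combine uniform dependence with Simon's decomposition of types \cite{SiDec} to prove the finiteness theorem.

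\section{Preliminaries}

Fix a finite relational language $L$ and an integer $r\geq 2$ bounding its arities. Let $\nu(n)$ be the number of quantifier-free $n$-types in $L$. A finite or countable $L$-structure is \emph{homogeneous} if every isomorphism between finite substructures extends to an automorphism. As above, $\C$ is the class of dependent homogeneous $L$-structures; it contains the finite homogeneous ones. We write $[n]$ for $\{1,\dots,n\}$.

A homogeneous structure $M$ eliminates quantifiers. Hence the type of a tuple is determined by the types of its subtuples of length at most $r$. We refer to this as \emph{bounded arity}.

The \emph{age} $\Age(M)$ is the class of finite structures that embed in $M$. It determines $M$. A \emph{bound} of $M$ is a finite structure that is not in $\Age(M)$, although all its proper substructures are. Any countable structure whose age is contained in $\Age(M)$ embeds in $M$. So countable configurations in a monster model $\U\succ M$ can be copied into $M$ over any finite subset of $M$.

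Write $M\sim_k M'$ if $M$ and $M'$ have the same substructures of size at most $k$. These relations define a metrizable topology on the homogeneous $L$-structures. Homogeneity of a countable $L$-structure is expressed by a set of first order sentences, so an ultraproduct of homogeneous structures is elementarily equivalent to a homogeneous structure. The space of all homogeneous $L$-structures is therefore compact.

\subsection{Indiscernible sequences and dimensions}

The terms of our sequences are finite tuples, and $J(t)$ denotes the term of $J$ with index $t$. Indiscernible sequences may be finite, but have length at least $r$.

Suppose that $J_1,\dots,J_m$ are mutually indiscernible over $c$. Their \emph{joint pattern} over $c$ is the type over $c$ of a tuple formed by $r$ increasing terms from each $J_l$. When $m=1$ we call it the \emph{pattern}. By bounded arity, the joint pattern and the index sets determine the type of the sequences over $c$.

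As there are finitely many patterns, every $\omega$-sequence of tuples of a fixed length has an infinite subsequence which is indiscernible over a given finite set. By \emph{extraction} we mean the usual application of the finite product Ramsey theorem and compactness. It makes several sequences, or a two-dimensional array, indiscernible while preserving every formula that held for all increasing choices of indices.

\begin{definition}\label{def:dim}
Let $\mathcal P$ be the finite set of quantifier-free types of $r$-tuples of $(r-1)$-tuples. For $\tau\in\mathcal P$, the \emph{dimension} $\dim_\tau(M)\in\mathbb N\cup\{\infty\}$ is the supremum of the lengths of the indiscernible sequences in $M$ with pattern $\tau$. It is $0$ if there is no such sequence.
\end{definition}

If $\dim_\tau(M)=\infty$, then by compactness and homogeneity every finite indiscernible sequence in $M$ with pattern $\tau$ extends to one indexed by $\Q$.

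\subsection{Dependence and dp-rank}

A structure is \emph{dependent} if no formula has the independence property. For a homogeneous structure it is enough to check the atomic formulas $\phi(x,y)$ with $x$ a single variable and $|y|=r-1$. We refer to \cite{Guide} for background.

The \emph{dp-rank} of $M$ is the supremum of the $n$ for which $\U$ contains $n$ mutually indiscernible infinite sequences and an element over which none of them is indiscernible. Naming parameters does not change it.

\begin{fact}[\cite{KOU}; see also {\cite[Section 4.2]{Guide}}]\label{fact:dp}
\leavevmode
\begin{enumerate}
\item The dp-rank is at least $n$ if and only if there are formulas $\phi_l(x,y_l)$ and mutually indiscernible $\Q$-indexed sequences $J_l$, for $l\in[n]$, such that for each $\eta\in\Q^n$ some element $a$ satisfies
\[\phi_l(a,J_l(t))\iff t=\eta_l\qquad(l\in[n],\ t\in\Q).\]
\item Suppose that the dp-rank is at most $D$, and let $e$ be a finite tuple. From any finite family of mutually indiscernible infinite sequences one can discard at most $D|e|$ members so that the others are mutually indiscernible over $e$.
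\end{enumerate}
\end{fact}

We need the Sauer--Shelah lemma in the form due to Pajor.

\begin{fact}[\cite{Pa}]\label{fact:pajor}
A family $\mathcal F$ of subsets of a finite set shatters at least $|\mathcal F|$ subsets.
\end{fact}

It follows that each $M\in\C$ has polynomially many 1-types over finite sets. A configuration as in Fact \ref{fact:dp}(1) gives $N^n$ types over $O(N)$ parameters, so each $M\in\C$ has finite dp-rank.

\subsection{Flows and finite permutation groups}

Let a group $G$ act by homeomorphisms on a compact Hausdorff space $S$, and diagonally on its powers. The \emph{enveloping semigroup} $E$ is the closure of the image of $G$ in $S^S$. The orbit closure of $q\in S^n$ is $Eq$. In particular, $E$ maps each closed invariant subset of $S^n$ into itself.

\begin{fact}[Ellis; see \cite{Au}]\label{fact:ellis}
Let $u$ be an idempotent in a minimal left ideal of $E$; such an idempotent exists. Then $H=uEu$ is a group with identity $u$, acting on $F=uS$. The orbit closure of each point of $F^n$ is a minimal subflow of $S^n$.
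\end{fact}

Two points $q,q'\in F^n$ in the same minimal subflow are conjugate under $H$, since $q'=pq$ with $p\in E$ implies $q'=(upu)q$.

\begin{fact}[{\cite[Theorem 2]{CH}}]\label{fact:CH}
Let $(F_j)_{j<\omega}$ be finite structures in a fixed finite language, in which the orbits of $\Aut(F_j)$ on 4-tuples are named by relation symbols. Then any infinite ultraproduct of the $F_j$ is Lie coordinatizable. In particular, either it is stable or it interprets, with parameters, an infinite vector space over a finite field.
\end{fact}

In the terminology of \cite{CH}, the ultraproduct is strongly 4-quasifinite. The last sentence follows from the definition of Lie coordinatization in \cite[Section 2.1]{CH}. The structure is analysed in finitely many steps by finite sets and fully embedded geometries. If all the geometries are pure sets, it is $\omega$-stable. Each of the other geometries interprets an infinite vector space over a finite field once parameters are named.

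\subsection{Generically stable partial types}

We recall some definitions from \cite{SiDec}. Let $\pi(x)$ be a consistent partial type over $\U$, closed under logical consequence. It is \emph{ind-definable} over $A$ if each set $\{b:\phi(x,b)\in\pi\}$ is a union of $A$-definable sets. It is \emph{generically stable} over $A$ if, in addition, the following holds: whenever $a_i\models\pi|Aa_{<i}$ for all $i<\omega$, each formula of $\pi$ is satisfied by all but finitely many $a_i$.

If $a\models\pi|A$, then $\tp(a/A)\cup\pi$ is consistent. If $q(y)$ is a global $A$-invariant type and $A\subseteq A'$, then $(\pi\otimes q)|A'$ says that $y\models q|A'$ and $x\models\pi|A'y$. Finally, $(A,a)$ denotes the set $A$ with the structure induced by the $a$-definable relations.

\begin{fact}[{\cite[Theorem 4.1]{SiDec}}]\label{fact:dec}
In a dependent theory, let $p=\tp(a/A)$. There is $\pi(x)$, generically stable over $A$, with $\pi|A\subseteq p$ and the following property. If $(A',a)\succ(A,a)$ is $|A|^+$-saturated and $q(y)$ is a global type finitely satisfiable in $A$, then $\tp(a/A')\cup(\pi\otimes q)|A'$ implies a complete type in $xy$ over $A$, namely $(q\otimes p)|A$.
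\end{fact}

We use the following consequence, which is a form of \cite[Theorem 0.1]{SiDec}.

\begin{lemma}\label{lem:dec}
Let $\U$ be a monster model of the theory of a member of $\C$, let $a$ be an element and $A$ an infinite small set, and let $\pi$ be as in Fact \ref{fact:dec}. There are a finite tuple $d$ from $A$, a $d$-invariant set of formulas $\pi_0\subseteq\pi$ and an integer $k\geq r-1$ such that for every finite $A_0\subseteq A$ there is $e\in A^k$ with
\[\tp(a/de)\cup\pi_0\vdash\tp(a/A_0).\]
\end{lemma}

\begin{proof}
Take $A'$ as in the fact, and let $|y|=r-1$. By ind-definability, the condition $x\models\pi|A'y$ is expressed by formulas $\delta(x,y,e)$, where $e$ is from $A'$ and $\delta$ is a formula over $A$ all of whose instances $\delta(x,b,e')$ lie in $\pi$. The element $a$ satisfies all such instances over $A$, and hence over $A'$.

Let $q(y)$ be finitely satisfiable in $A$. By compactness there are $\chi_q(y)\in q$, a finite tuple $e_q$ from $A'$ and a formula $\delta_q$ as above such that
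\[\tp(a/e_q)\cup\{\chi_q(y),\ \delta_q(x,y,e_q)\}\]
decides the type of $xy$ over $\emptyset$. The types finitely satisfiable in $A$ form a compact set, so finitely many of the $\chi_q$ cover $A^{r-1}$. Let $e$ be the concatenation of the corresponding $e_q$, padded to length at least $r-1$. Let $d$ list the parameters of the corresponding $\delta_q$, and let $\pi_0$ be the set of all their instances.

Then $\tp(a/de)\cup\pi_0\vdash\tp(a/b)$ for every $b\in A^{r-1}$. Whether this implication holds depends only on $\tp(aeb/d)$, so it is expressed by a formula. By elementarity, some $e$ from $A$ satisfies it for all $b\in A_0^{r-1}$. The result follows by bounded arity.
\end{proof}

\section{Bounding the dp-rank}\label{sec:dp}

\begin{lemma}\label{lem:diagonal}
In a dependent theory, let $J_1,\dots,J_m$ be mutually indiscernible $\Q$-indexed sequences. If the diagonal sequence $(J_1(t),\dots,J_m(t))_{t\in\Q}$ is indiscernible over $B$, then $J_1,\dots,J_m$ are mutually indiscernible over $B$.
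\end{lemma}

\begin{proof}
Select finitely many terms from each $J_l$. Their type over $B$ depends only on how the indices selected from the different sequences are interleaved. Any two interleavings are connected by moves of the following kind and their inverses: an index of one sequence $J_l$, equal to an index $v$ selected from some other sequences, is displaced slightly to the left or to the right.

Suppose that such a move changes the truth value of a formula $\psi(y,y',e)$. Here $y$ stands for the term that is moved, $y'$ for the other selected terms with index $v$, and $e$ consists of the remaining selected terms and parameters from $B$. Choose $v_0<v_1<\cdots$ in an interval around $v$ that contains no other selected index, and let $b_i$ be the tuple corresponding to $y'$ at index $v_i$.

Given $X\subseteq\omega$, put $u_i=v_i$ if $i\in X$, and otherwise obtain $u_i$ by displacing $v_i$ slightly in the direction of the move. Then $\psi(J_l(u_i),b_i,e)$ has one truth value for $i\in X$ and the other for $i\notin X$. By mutual indiscernibility, the type of $(J_l(u_i),b_i)_{i<\omega}$ does not depend on $X$. So $\psi$ has the independence property, a contradiction.
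\end{proof}

For the rest of the paper, put $D=\nu(r^2)$.

\begin{prop}\label{prop:dp}
Every $M\in\C$ has dp-rank at most $D$.
\end{prop}

\begin{proof}
Let $n<\omega$ be the dp-rank of $M$, and take $\phi_l$ and $J_l$ as in Fact \ref{fact:dp}(1). Fix $k\in\{0,\dots,n\}$. For $s,t\in\Q$, consider the element associated with the tuple $\eta$ whose first $k$ coordinates are $s$ and whose other coordinates are $t$. By extraction we obtain an array $(a^k_{s,t})_{s,t\in\Q}$ and $\Q$-indexed sequences $P^k_l$ ($l\leq k$) and $Q^k_l$ ($k<l\leq n$) such that:
\begin{itemize}
\item the type of a finite rectangular subarray depends only on its numbers of rows and columns;
\item the $P^k_l$ are mutually indiscernible, and so are the $Q^k_l$;
\item $\phi_l(a^k_{s,t},P^k_l(s'))\iff s'=s$, and $\phi_l(a^k_{s,t},Q^k_l(t'))\iff t'=t$.
\end{itemize}

By bounded arity, the type of the array is determined by that of an $r\times r$ subarray. So if $n>D$, there are $k<k'$ for which the two arrays have the same type. After applying an automorphism, we may assume that they are the same array $(a_{s,t})$.

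Consider the diagonal sequences $P(s)=(P^{k'}_l(s))_{l\leq k'}$ and $Q(t)=(Q^k_l(t))_{l>k}$. By another extraction we may assume that $P$ and $Q$ are mutually indiscernible. This preserves the type of $P$, the type of $Q$, and their stated relations with the array. Apply Lemma \ref{lem:diagonal} to $P$ over $Q$, and to $Q$ over $P$. It shows that the $k'+(n-k)$ sequences $P^{k'}_l$ and $Q^k_l$ are all mutually indiscernible. None of them is indiscernible over $a_{0,0}$. As $k'+(n-k)>n$, this contradicts the choice of $n$.
\end{proof}

\section{The finite part of a dependent homogeneous structure}\label{sec:finite}

Let $M\in\C$, let $c$ be a tuple from $M$ and let $x$ be a tuple of variables, both of length at most $k$. The group $G=\Aut(M/c)$ acts on the compact metrizable space $S=S_x(M)$. We identify $M^{|x|}$ with the dense set of realized types. Choose $u$, $F$ and $H$ as in Fact \ref{fact:ellis}.

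Ellis groups of flows of types are studied in \cite{KNS}, and $F$ is closely related to Hrushovski's core \cite{Hr}. What we need is that the permutation group $(H,F)$ is finite and is controlled by $L$ and $k$ alone. The first lemma adapts the standard proof that, in a dependent theory, an invariant type is determined by its Morley sequence \cite[Section 2.2]{Guide}.

\begin{lemma}\label{lem:flows}
Let $(d_t)_{t<\omega}$ and $(d'_t)_{t<\omega}$ be $c$-indiscernible sequences in $(M^{|x|})^n$ with the same pattern over $c$, converging in $S^n$ to $q$ and $q'$ respectively. Then the orbit closures of $q$ and $q'$ meet. Consequently, $S^n$ has at most $\nu(k+rnk)$ minimal subflows.
\end{lemma}

\begin{proof}
Otherwise some clopen $U\subseteq S^n$ contains $\overline{Gq}$ and misses $\overline{Gq'}$. For tuples from $M$, membership in $U$ is given by a formula over $M$. We construct $f_0,f_1,\dots$ in $M$ such that $f_{\leq h}\equiv_c d_{\leq h}$ for all $h$, and $f_h\in U$ exactly when $h$ is even. This will contradict dependence.

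Suppose that $f_{<h}$ is given and that $h$ is even. Choose $g\in G$ sending $d_{<h}$ to $f_{<h}$. The tuples $gd_t$ converge to $gq\in U$, so we can take $f_h=gd_t$ for a large $t$. When $h$ is odd, use the sequence $(d'_t)$, which has the same type over $c$.

Every point of $S^n$ is a limit of tuples from $M$, and hence of a $c$-indiscernible sequence of them. Distinct minimal subflows are disjoint, so their points give different patterns. There are at most $\nu(k+rnk)$ patterns.
\end{proof}

\begin{lemma}\label{lem:finite}
The set $F$ is finite, and $H$ has at most $\nu(k+rnk)$ orbits on $F^n$. Moreover, there is a map $\iota\colon F\to M^{r|x|}$ such that two tuples from $F$ are conjugate under $H$ whenever their images under $\iota$ have the same type over $c$.
\end{lemma}

\begin{proof}
The bound on orbits follows from Fact \ref{fact:ellis} and Lemma \ref{lem:flows}. A pair of distinct points of $F$ lies in a minimal subflow of $S^2$, which must be disjoint from the diagonal. There are finitely many such subflows, so their union is at positive distance from the diagonal. Thus $F$ is a uniformly discrete subset of a compact metric space, and is finite.

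Regard an enumeration of $F$ as a point of $S^{|F|}$. Choose a $c$-indiscernible sequence in $M$ converging to it, and write its term of index $t$ as $(d_t(q))_{q\in F}$. Put $\iota(q)=(d_0(q),\dots,d_{r-1}(q))$. Suppose that $\iota(\bar q)\equiv_c\iota(\bar q')$. Then the sequences $(d_t(\bar q))_t$ and $(d_t(\bar q'))_t$ have the same pattern over $c$. By Lemma \ref{lem:flows}, $\bar q$ and $\bar q'$ lie in the same minimal subflow, so they are conjugate under $H$.
\end{proof}

A \emph{ladder} of length $\ell$ for a binary relation $R$ consists of elements $p_i,q_j$, for $i,j\in[\ell]$, such that $R(p_i,q_j)\iff i\leq j$. The next proof includes a version of Macpherson's argument that finitely homogeneous structures interpret no infinite groups \cite{Mac}; see also \cite{Wa}.

\begin{prop}\label{prop:ladder}
There is $\ell$, depending only on $L$ and $k$, such that no $H$-invariant binary relation on $F$ has a ladder of length $\ell$.
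\end{prop}

\begin{proof}
Suppose not. For each $j$, take data $M_j,c_j,F_j,H_j,\iota_j$ as above with an invariant relation that has a ladder of length $j$. By Lemma \ref{lem:finite}, we can make the $F_j$ into structures in a fixed finite language by naming the orbits of $H_j$ on 4-tuples. These are then also the orbits of $\Aut(F_j)$ on 4-tuples.

A non-principal ultraproduct $F^*$ of the $F_j$ is unstable. By Fact \ref{fact:CH}, it interprets an infinite vector space over a finite prime field $\mathbb F$, using a tuple of parameters $f=(f_j)_j$. Say that vectors are represented by $m$-tuples, and let $\chi(z_0,\dots,z_r,f)$ express that the vectors represented by $z_0,\dots,z_r$ have sum zero. By \L o\'s's theorem, for each $h$ there are $j$ and a map $\rho\colon\mathbb F^h\to F_j^m$ such that
\[F_j\models\chi(\rho(v_0),\dots,\rho(v_r),f_j)\iff v_0+\dots+v_r=0.\]

Colour each $(r+1)\times h$ matrix over $\mathbb F$, with rows $v_0,\dots,v_r$, by the type in $M_j$ of
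\[\big(\iota_j\rho(v_0),\dots,\iota_j\rho(v_r),\iota_j(f_j),c_j\big).\]
The number of colours is bounded independently of $h$. Since $H_j$ preserves $\chi$, Lemma \ref{lem:finite} shows that the colour determines whether the rows have sum zero.

Let $\Sigma\subseteq\mathbb F^{r+1}$ be the set of columns whose entries have sum zero, and view words of length $h$ over $\Sigma$ as matrices. If $h$ is large enough, the Hales--Jewett theorem \cite{HJ} gives a word $w(\ast)$, in which the variable $\ast$ occurs, such that all the $w(\sigma)$ with $\sigma\in\Sigma$ have the same colour.

Let $\varepsilon$ be the column $(1,0,\dots,0)$. On any $r$ rows, $\varepsilon$ agrees with some $\sigma\in\Sigma$, so $w(\varepsilon)$ agrees with $w(\sigma)$ on those rows. By bounded arity, $w(\varepsilon)$ has the same colour as $w(0)$. But the rows of $w(0)$ have sum zero and those of $w(\varepsilon)$ do not, a contradiction.
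\end{proof}

The following consequence is what we use in the next section.

\begin{corollary}\label{cor:separation}
For every $k$ there is $\ell$ with the following property. Let $M\in\C$, and let $\theta^+(x,y)$ and $\theta^-(x,y)$ be formulas over a tuple $c$ from $M$, where $|c|,|x|,|y|\leq k$. Suppose that $M$ contains tuples $a_i,b_j$, for $i,j\in[\ell]$, such that $\theta^+(a_i,b_j)$ holds for $i\leq j$ and $\theta^-(a_i,b_j)$ holds for $i>j$. Then there are $a,b,b'$ in $\U$ with
\[b\equiv_M b',\qquad\theta^+(a,b),\qquad\theta^-(a,b').\]
\end{corollary}

\begin{proof}
Adding dummy variables, assume that $|x|=|y|$. Take $\ell$ from Proposition \ref{prop:ladder}. Let $R^{\pm}\subseteq S^2$ be the set of pairs $(p,q)$ for which $p(x)\cup q(y)\cup\{\theta^\pm(x,y)\}$ is consistent. Both sets are closed and $G$-invariant, so they are preserved by the enveloping semigroup. In particular $R^+\cap F^2$ is $H$-invariant.

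Put $p_i=u\tp(a_i/M)$ and $q_j=u\tp(b_j/M)$. Then $R^+(p_i,q_j)$ holds for $i\leq j$, and $R^-(p_i,q_j)$ holds for $i>j$. These points do not form a ladder for $R^+$, so some pair $(p_i,q_j)$ with $i>j$ lies in both $R^+$ and $R^-$. Let $a$ realize $p_i$, and choose realizations $b,b'$ of $q_j$ accordingly.
\end{proof}

\section{Uniform dependence}\label{sec:uniform}

\begin{theorem}\label{th:uniform}
There is an integer $d$, depending only on $L$, such that every $M\in\C$ has at most $n^d$ 1-types over any set of size $n\geq2$.
\end{theorem}

\begin{proof}
Fix an atomic formula $\phi(x,y)$ with $|x|=1$ and $|y|=r-1$. An element $a$ \emph{separates} $b$ and $b'$ if $\phi(a,b)$ and $\phi(a,b')$ have different truth values. A set $Z$ of elements \emph{shatters} $b_1,\dots,b_n$ if for every $X\subseteq[n]$ some $a\in Z$ satisfies $\phi(a,b_j)\iff j\in X$. By the Sauer--Shelah lemma and quantifier elimination, it suffices to bound the size of shattered sets uniformly over $\C$. Consider the following statement.

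\begin{quote}
$(\ast_m)$ For every $n$ there are $M\in\C$, tuples $b_1,\dots,b_n$ and $\Q$-indexed sequences $J_1,\dots,J_m$ of $y$-tuples in $M$ such that the $J_l$ are mutually indiscernible over $b_1,\dots,b_n$, and the set of elements that separate $J_l(0)$ and $J_l(1)$ for every $l\in[m]$ shatters $b_1,\dots,b_n$.
\end{quote}

If there is no uniform bound, then $(\ast_0)$ holds. On the other hand, $(\ast_{D+1})$ is false by Proposition \ref{prop:dp}. So it is enough to show that $(\ast_m)$ implies $(\ast_{m+1})$.

Assume $(\ast_m)$ and fix $n$. We first choose some constants. Put
\[h=4\big(D(n+r)(r-1)+1\big).\]
Choose $n_1$ so large that at most a quarter of the subsets of $[n_1]$ have size less than $n$. Let $W$ be the set of pairs $(i,X)$ with $i\in[h]$ and $X\subseteq[n_1]$. Let $\ell$ be given by Corollary \ref{cor:separation} for
\[k=|W|+(r-1)(n_1+2mh).\]

Now apply $(\ast_m)$ with $n_1+\ell$ tuples. This gives a structure $M$, sequences $J_1,\dots,J_m$, and tuples $b_1,\dots,b_{n_1},b'_1,\dots,b'_\ell$. Let $c$ consist of $b_1,\dots,b_{n_1}$ and the terms $J_l(2i)$ and $J_l(2i+1)$, for $l\in[m]$ and $i\in[h]$. Let $\bar x=(x_w)_{w\in W}$. Let $\xi(\bar x)$ be the formula over $c$ which says, for each $w=(i,X)$, that:
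\begin{itemize}
\item $\phi(x_w,b_j)\iff j\in X$, for all $j\in[n_1]$;
\item $x_w$ separates $J_l(2i)$ and $J_l(2i+1)$, for all $l\in[m]$.
\end{itemize}

\begin{claim}
In $\U$ there are a realization $(a_w)_{w\in W}$ of $\xi$ and an $M$-indiscernible sequence $(K(t))_{t<\omega}$ such that $a_w$ separates $K(0)$ and $K(1)$ for at least half of the $w\in W$.
\end{claim}

\begin{claimproof}
Put
\[\theta^+(\bar x,y)=\xi(\bar x)\wedge\bigwedge_{w}\phi(x_w,y),\qquad
\theta^-(\bar x,y)=\xi(\bar x)\wedge\bigwedge_{w}\neg\phi(x_w,y).\]
By mutual indiscernibility, the shattering in $(\ast_m)$ also holds with $2i,2i+1$ in place of $0,1$. Choosing coordinates one at a time, we find for each $v\in[\ell]$ a tuple $\bar a_v$ in $M$ that satisfies $\theta^+(\bar a_v,b'_j)$ for $v\leq j$ and $\theta^-(\bar a_v,b'_j)$ for $v>j$. Corollary \ref{cor:separation} then gives a realization $(a_w)$ of $\xi$ and tuples $b\equiv_M b'$ that are separated by every $a_w$.

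Let $(d_1,d_2,\dots)$ be a Morley sequence over $Mbb'$ of a global coheir of $\tp(b/M)$. Both $(b,d_1,d_2,\dots)$ and $(b',d_1,d_2,\dots)$ are indiscernible over $M$. Each $a_w$ separates the first two terms of one of them. So one of these sequences is as required.
\end{claimproof}

For $i\in[h]$, let $\mathcal F_i$ be the family of those $X\subseteq[n_1]$ for which $a_{(i,X)}$ separates $K(0)$ and $K(1)$. For $l\in[m]$, let $J_{l,i}$ be the restriction of $J_l$ to the interval $[2i,2i+2)$.

\begin{claim}
There are $i\in[h]$ and $Y\subseteq[n_1]$ of size $n$ such that $\mathcal F_i$ shatters $Y$, and the sequences $J_{1,i},\dots,J_{m,i},K$ are mutually indiscernible over $b_Y=(b_j)_{j\in Y}$.
\end{claim}

\begin{claimproof}
We have $\sum_i|\mathcal F_i|\geq h2^{n_1}/2$. By Fact \ref{fact:pajor} and the choice of $n_1$, there are at least $h2^{n_1}/4$ pairs $(i,Y)$ such that $|Y|\geq n$ and $\mathcal F_i$ shatters $Y$. Hence some $Y$ with $|Y|\geq n$ is shattered by at least $h/4$ of the families $\mathcal F_i$. Shrink it so that $|Y|=n$.

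Let $e$ consist of $b_Y$ and $K(0),\dots,K(r-1)$. Then $|e|=(n+r)(r-1)$, so $D|e|<h/4$. The $mh$ sequences $J_{l,i}$ are mutually indiscernible. By Proposition \ref{prop:dp} and Fact \ref{fact:dp}(2), there is $i$ such that $\mathcal F_i$ shatters $Y$ and $J_{1,i},\dots,J_{m,i}$ are mutually indiscernible over $e$.

These sequences and $b_Y$ lie in $M$, over which $K$ is indiscernible. An atomic formula involves at most $r$ terms of $K$, and they can be replaced by terms occurring in $e$. So the $J_{l,i}$ are mutually indiscernible over $b_YK$, and the claim follows.
\end{claimproof}

The elements $a_{(i,X)}$ with $X\in\mathcal F_i$ shatter $b_Y$. Each of them separates $J_l(2i)$ and $J_l(2i+1)$ for all $l$, and also separates $K(0)$ and $K(1)$. The existence of such elements depends only on the joint pattern of $J_{1,i},\dots,J_{m,i},K$ over $b_Y$. Taking $\Q$-indexed sequences in $M$ with this joint pattern, we obtain $(\ast_{m+1})$ for $n$.
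\end{proof}

\begin{corollary}\label{cor:compact}
There is a universal $L$-sentence that holds in a homogeneous $L$-structure if and only if the structure is dependent. Ultraproducts of members of $\C$ are dependent, and $\C$ is compact.
\end{corollary}

\begin{proof}
The sentence says that no atomic formula $\phi(x,y)$ with $|x|=1$ and $|y|=r-1$ shatters a set larger than the bound just obtained. It defines a closed subset of the compact space of homogeneous $L$-structures, and is preserved under ultraproducts.
\end{proof}

\section{Bounds and finiteness}\label{sec:bounds}

We now show that a large bound of a member of $\C$ always comes from a large finite dimension. A bound gives a covering of the structure by finitely many definable sets. We first show that these sets are small in the sense of the next definition, and then that a covering by small sets forces a finite dimension.

\begin{definition}
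Let $\theta(x,y)$ be a formula over $c$, with $|x|=1$. A tuple $(a_1,\dots,a_N)$ is \emph{$s$-scattered} for $\theta$ if for every $b$ there are at most $s$ indices $i$ such that $\theta(a_i,b)$ holds.
\end{definition}

This is a first order property of $a_1,\dots,a_N,c$, and it passes to subtuples.

\subsection{Coverings}

The use of a greatest element in the next proof follows the idea of Simon's finite axiomatization of distal finitely homogeneous structures \cite[Theorem 8.3]{Si}.

\begin{prop}\label{prop:scattered}
For $j<\omega$, let $M_j\in\C$ and let $B_j$ be a bound of $M_j$, with $|B_j|\to\infty$. Write $B_j=A_j\cup\{a_j\}$, where $a_j\notin A_j$, and identify $A_j$ with a substructure of $M_j$. Fix a non-principal ultrafilter on $\omega$. Then there are a formula $\theta(x,y,z)$ with $|x|=1$ and $|y|=r-1$, tuples $c_j$ from $A_j$ and an integer $s$ such that:
\begin{enumerate}
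\item for almost all $j$, the sets $\theta(M_j,b,c_j)$ with $b\in A_j^{r-1}$ cover $M_j$;
\item for each $N$, for almost all $j$, the structure $M_j$ contains a tuple of length $N$ which is $s$-scattered for $\theta(x,y,c_j)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M^*$, $A$ and $B=A\cup\{a\}$ be the ultraproducts of the $M_j$, the $A_j$ and the $B_j$. By Corollary \ref{cor:compact}, $M^*$ is dependent. Each finite substructure of $B$ is isomorphic to a proper substructure of almost every $B_j$, so it embeds in $M^*$. By quantifier elimination we may regard $a$ as an element of a monster model $\U\succ M^*$. Take $\pi$, $\pi_0$, $d$ and $k$ from Lemma \ref{lem:dec}.

For $e,e'\in A^k$, write $e\succeq e'$ if
\[\tp(a/de)\cup\pi_0\vdash\tp(a/de').\]
This is a preorder, and by Lemma \ref{lem:dec} any two elements have an upper bound. Since $\pi_0$ is $d$-invariant, the relation depends only on $\tp(aee'/d)$. It is therefore defined in $B$ by a quantifier-free formula with parameters $a,d$. For almost all $j$, this formula defines a directed preorder on the finite set $A_j^k$, which has a greatest element. By \L o\'s's theorem, $\succeq$ has a greatest element $e$. Put $c=de$, represented by $(c_j)_j$. Then
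\begin{equation}\label{eq:top}
\tp(a/c)\cup\pi_0\vdash\tp(a/b)\qquad\text{for every }b\in A^{r-1}.
\end{equation}

For $b\in A^{r-1}$, let $\chi_b(y,z)$ and $\psi_b(x,y)$ be quantifier-free formulas isolating $\tp(bc)$ and $\tp(ab)$. Only finitely many pairs of types occur, so we can put
\[\theta(x,y,z)=\bigvee_{b\in A^{r-1}}\big(\chi_b(y,z)\wedge\neg\psi_b(x,y)\big).\]

For almost all $j$, the same pairs of quantifier-free types occur in $B_j$, with $a_j,c_j$ in place of $a,c$. For such a $j$, suppose that $a'\in M_j$ satisfies none of the formulas $\theta(x,b,c_j)$ with $b\in A_j^{r-1}$. Then $a'b$ has the same quantifier-free type as $a_jb$ for all these $b$. So sending $a_j$ to $a'$ embeds $B_j$ in $M_j$, which is impossible. This proves (1).

The left side of \eqref{eq:top} is invariant over $c$. Hence it implies $\psi_b(x,b')$ whenever $b\in A^{r-1}$ and $b'\equiv_c b$. In other words,
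\[\tp(a/c)\cup\pi_0\vdash\neg\theta(x,b',c)\qquad\text{for every }b'\in\U^{r-1}.\]
Choose $a'_i\models\tp(a/A)\cup\pi|Aa'_{<i}$ for $i<\omega$. Passing to a subsequence, assume that $(a'_i)$ is indiscernible over $c$. Each of the implications above uses only finitely many formulas of $\pi$. So by generic stability, each $\theta(x,b',c)$ holds of only finitely many $a'_i$. By indiscernibility and compactness, there is a bound $s$ on their number that does not depend on $b'$. Thus $M^*$ contains $s$-scattered tuples of every finite length, and (2) follows by \L o\'s's theorem.
\end{proof}

\begin{prop}\label{prop:cover}
For all $k,s$ and $n\geq r$ there is $N$ with the following property. Let $M\in\C$, and let $\theta(x,y)$ be a formula over a $k$-tuple $c$ from $M$, with $|x|=1$ and $|y|=r-1$. Let $A\subseteq M$ be a finite set such that the sets $\theta(M,b)$ with $b\in A^{r-1}$ cover $M$. If there is an $s$-scattered tuple of length $N$, then $A^{r-1}$ contains an indiscernible sequence of length $n$ whose pattern has finite dimension in $M$.
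\end{prop}

\begin{proof}
Suppose that every indiscernible sequence of length $n$ in $A^{r-1}$ has a pattern of infinite dimension. We define integers $N_{D+1}=2,N_D,\dots,N_0=N$ by downward recursion, depending only on $L,k,s,n$, and prove the following by induction on $m\leq D+1$.

\begin{quote}
$(\dagger_m)$ There are $\Q$-indexed sequences $J_1,\dots,J_m$ of $y$-tuples, mutually indiscernible over $c$, and an $s$-scattered tuple $(a_1,\dots,a_{N_m})$ such that $\theta(a_i,J_l(i'))\iff i=i'$ for all $l\in[m]$ and $i,i'\in[N_m]$.
\end{quote}

The statement $(\dagger_0)$ is our hypothesis. In $(\dagger_{D+1})$, none of the sequences is indiscernible over $ca_1$, which contradicts Proposition \ref{prop:dp}. So it remains to carry out the inductive step.

Assume $(\dagger_m)$. The existence of the $a_i$ depends only on the joint pattern of the $J_l$ over $c$. By extraction, we may therefore assume that the $J_l$ are mutually indiscernible over $cA$ and that everything lies in $M$. For each $i$, choose $b_i\in A^{r-1}$ with $\theta(a_i,b_i)$.

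Let $e$ consist of $c$ and the terms $J_l(1),\dots,J_l(r)$ for $l\in[m]$, so that $|e|=k+mr(r-1)$. Put
\[v=D|e|+1,\qquad N'=\max(n,\ rv,\ s+1,\ N_{m+1}).\]
We take $N_m$ large enough for Ramsey's theorem to give a set $I\subseteq[N_m]$ of size $N'$ such that $(a_ib_i)_{i\in I}$ is indiscernible over $e$. The number of colours involved depends only on $L$ and $|e|$.

For $i,i'\in I$ we have $\theta(a_i,b_{i'})\iff i=i'$. Otherwise, by indiscernibility, the first or the last $b_{i'}$ would satisfy $\theta(a_i,b_{i'})$ for all $N'>s$ indices $i\in I$. Moreover, by bounded arity, $J_1,\dots,J_m$ and $(b_i)_{i\in I}$ are mutually indiscernible over $c$. Let $\sigma$ be their joint pattern over $c$.

\begin{claim}
The type $\sigma$ is the joint pattern of $m+1$ sequences indexed by $\Q$ and mutually indiscernible over $c$.
\end{claim}

\begin{claimproof}
By assumption, the pattern of $(b_i)_{i\in I}$ has infinite dimension. Extend this sequence to an indiscernible one indexed by $\Q$. Cut the extension into infinite convex pieces $K_1,\dots,K_v$, each containing at least $r$ of the $b_i$. These pieces are mutually indiscernible.

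Let $e'$ consist of $c$ and any $r$ increasing terms from each $J_l$. By Fact \ref{fact:dp}(2), some $K_w$ is indiscernible over $e'$. As $K_w$ contains $r$ of the $b_i$, any $r$ increasing terms of $K_w$ realize $\sigma$ together with $e'$.

Colour $e'$ by such a $w$. By the finite product Ramsey theorem, the $J_l$ have arbitrarily long finite subsequences on which this colour is constant. So there are $m+1$ arbitrarily long sequences in which every choice of $r$ increasing terms from each sequence realizes $\sigma$. By compactness, there are such sequences indexed by $\Q$, and by bounded arity they are mutually indiscernible over $c$.
\end{claimproof}

The terms with indices $1,\dots,N'$ in the new sequences have the same type over $c$ as the terms $J_l(i)$ and $b_i$ with $i\in I$. A conjugate of $(a_i)_{i\in I}$ over $c$ therefore witnesses $(\dagger_{m+1})$.
\end{proof}

\begin{theorem}\label{th:bounds}
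There is a function $g$, depending only on $L$, with the following property. Let $n\geq r$, let $M\in\C$, and let $B$ be a bound of $M$ with $|B|\geq g(n)$. Then some proper substructure of $B$ contains an indiscernible sequence of length $n$ with a pattern $\tau\in\mathcal P$ such that $n\leq\dim_\tau(M)<\infty$.
\end{theorem}

\begin{proof}
The inequality $n\leq\dim_\tau(M)$ is automatic, as proper substructures of $B$ embed in $M$. If no value of $g(n)$ works, take counterexamples $(M_j,B_j)$ with $|B_j|\to\infty$ and apply Proposition \ref{prop:scattered}. Let $N$ be given by Proposition \ref{prop:cover} for $|z|$, $s$ and $n$. For almost all $j$, that proposition provides the required sequence in $A_j$, a contradiction.
\end{proof}

\subsection{The finiteness theorem}

\begin{theorem}\label{th:finite}
\leavevmode
\begin{enumerate}
\item In every infinite sequence $(M_i)_{i<\omega}$ of members of $\C$, some $M_i$ embeds in a later $M_j$.
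\item For every $k$ there are $M_1,\dots,M_t\in\C$ such that each $M\in\C$ embeds in some $M_i$ with $M\sim_kM_i$.
\item For every $n$, only finitely many members of $\C$ have all their finite dimensions at most $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with (3), and may assume that $n\geq r$. If the finite dimensions of $M$ are at most $n$, then by Theorem \ref{th:bounds} its bounds have size less than $g(n+1)$. There are finitely many sets of structures of that size, and the set of bounds determines $M$.

Next, given $M\in\C$, choose $k_M\geq k$ larger than the size of each of its bounds. This is possible by the previous paragraph, since $\mathcal P$ is finite. If $M'\sim_{k_M}M$, then no bound of $M$ embeds in $M'$. So $\Age(M')\subseteq\Age(M)$, and $M'$ embeds in $M$. The sets $\{M'\in\C:M'\sim_{k_M}M\}$ form an open cover of $\C$, and (2) follows from Corollary \ref{cor:compact}.

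For (1), pass to a subsequence such that $(M_i)$ converges to some $M\in\C$ and the set
\[\mathcal P_0=\{\tau\in\mathcal P:\dim_\tau(M_i)<\infty\}\]
does not depend on $i$. By the previous paragraph, we can fix $i$ with $\Age(M_i)\subseteq\Age(M)$. Choose $n\geq r$ larger than every finite dimension of $M_i$, and then $j>i$ with $M_j\sim_{g(n)}M$.

Suppose that $M_i$ does not embed in $M_j$. Then some bound $B$ of $M_j$ lies in $\Age(M_i)$, and hence in $\Age(M)$. As $M_j\sim_{g(n)}M$, we have $|B|>g(n)$. By Theorem \ref{th:bounds} applied to $M_j$, the structure $B$ contains an indiscernible sequence of length $n$ with a pattern $\tau\in\mathcal P_0$. Since $B$ embeds in $M_i$, this gives $n\leq\dim_\tau(M_i)<\infty$, contrary to the choice of $n$.
\end{proof}

Finally, say that $M$ has the \emph{Ramsey property} if $\Aut(M)$ is extremely amenable. By \cite{KPT}, this means that $\Age(M)$ is a Ramsey class of rigid structures. By the Ne\v set\v ril--R\"odl theorem \cite{NR}, adding a generic order to Henson's directed graphs gives continuum many such structures in one binary language.

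\begin{corollary}\label{cor:ramsey}
For each finite relational language $L$, only finitely many dependent homogeneous $L$-structures have the Ramsey property.
\end{corollary}

\begin{proof}
Otherwise there are $M_j\in\C$ with the Ramsey property and bounds $B_j$ of $M_j$ with $|B_j|\to\infty$. Take $\theta$, $c_j$ and $s$ from Proposition \ref{prop:scattered}. Put $k=|z|+1$ and choose $N>s\,\nu(k+rk)$. Fix $j$ for which both conclusions of that proposition hold, and let $(a_1,\dots,a_N)$ be $s$-scattered in $M_j$.

The group $G=\Aut(M_j/c_j)$ is open in $\Aut(M_j)$, so it is extremely amenable \cite{BPT}. Hence the orbit closure of $(\tp(a_i/M_j))_{i\in[N]}$ in $S_1(M_j)^N$ contains a fixed point $(q_1,\dots,q_N)$. Each formula $\theta(x,b,c_j)$ with $b$ in $M_j$ belongs to $q_i$ for at most $s$ indices $i$, because this condition is closed and $G$-invariant. Each $q_i$ contains such a formula, since finitely many of them cover $M_j$.

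So there are at least $N/s>\nu(k+rk)$ distinct types among the $q_i$. Each is fixed by $G$ and therefore forms a minimal subflow of $S_1(M_j)$. This contradicts Lemma \ref{lem:flows}.
\end{proof}

\end{document}
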